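\documentclass[10pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\cO{{\mathcal O}}
\def\eps{\varepsilon}
\newcommand{\acts}{\curvearrowright}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
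\DeclareMathOperator{\Spin}{Spin}

\title{Warped cones, coarse embeddings, and~superrigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that warped cones are superrigid. Let $\Gamma$ be a finitely generated dense subgroup of a compact simply connected Lie group $G$. If arbitrarily high levels of its warped cone embed coarsely into the warped cone over a free isometric action $\Delta\acts N$ on a closed manifold, then there are a homomorphism $\Gamma\to\Delta$ with finite kernel and an equivariant Lipschitz map $G\to N$. We assume neither a spectral gap nor finite presentability, and the groups may be free.

For actions with a spectral gap we obtain exact criteria, for coarse embeddability when $\Delta$ is hyperbolic and acts by translations, and for the existence of Lipschitz maps that do not collapse. This gives a continuum of super-expanders such that any sequence of uniformly Lipschitz maps from one of them to another sends most vertices into balls of bounded radius.

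Finally, warped cones over free isometric actions of non-amenable groups embed neither into lacunary hyperbolic groups nor into the super-expanders of Lafforgue.
\end{abstract}
\maketitle

\section{Introduction}\label{intro}

The warped cone of J.~Roe \cite{Roe} turns an action $\Gamma\acts M$ on a compact space into a family $\cO_\Gamma M$ of metric spaces, called its levels. For isometric actions on manifolds, the levels are quasi-isometric to expanders precisely when the action has a spectral gap \cite{Vigolo}, and suitable actions give super-expanders \cite{dLV,superexp}. A basic problem is to decide how much of the action can be read off from this family.

Sawicki \cite[Theorem 4.1]{Sawicki} proved that a quasi-isometry of warped cones \emph{induced} by a homeomorphism of connected base spaces conjugates the actions. For a general quasi-isometry $\cO_\Gamma M\simeq\cO_\Delta N$ he obtained a quasi-isometry $\Gamma\times\Z^{\dim M}\simeq\Delta\times\Z^{\dim N}$, as did de~Laat and Vigolo \cite{dLV}. Fisher, Nguyen, and van~Limbeek \cite[Theorem 1.5]{FNvL} then found an analogue of Mostow rigidity: free minimal isometric actions with quasi-isometric levels are commensurable. Their groups are finitely presented, have virtually no free abelian factors, and one of them satisfies a finiteness condition on automorphisms called property FSL.

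These results concern equivalences. The counterpart of Margulis superrigidity should describe when one warped cone \emph{embeds} into another, and here the known invariants say little. For instance, for all dense free subgroups of rank two in $\SU(2)$, the levels look locally like $\F_2\times\Z^3$ and have the same coarse fundamental group $\F_2$, which has an abundance of endomorphisms. We show that embeddings are nevertheless governed by morphisms of actions.

\subsection*{Results}
All manifolds below are closed and connected, all actions are isometric, and $\Gamma$ and $\Delta$ are finitely generated. The letter $G$ stands for a non-trivial compact, connected, and simply connected Lie group. We call an action $\Gamma\acts M$ \emph{semisimple} if it has finite stabilisers and is the restriction of an action of some $G$ to a dense subgroup $\Gamma$. The main example is the translation action $\Gamma\acts G$.

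Our main theorem (Theorem~\ref{main}) applies to coarse embeddings and, more generally, to \emph{regular} maps, which correspond to Lipschitz maps of graphs with fibres of bounded size (Definition~\ref{maps}).

\begin{thmx}\label{A}
Let $\Gamma\acts M$ be semisimple and let $\Delta\acts N$ be free. Assume that an unbounded sequence of levels of $\cO_\Gamma M$ embeds coarsely, or maps regularly, into $\cO_\Delta N$. Then there are a homomorphism $\varphi\colon\Gamma\to\Delta$ with finite kernel and a $\varphi$-equivariant Lipschitz map from the universal cover of $M$ to $N$.
\end{thmx}

Nothing is assumed about the dimensions of the manifolds or about which level is mapped to which. For translation actions of simple groups the theorem has a converse.

\begin{corx}\label{B}
Let $G$ be simple, let $\Gamma<G$ be dense, and let $\Delta$ be a subgroup of a compact connected Lie group $H$. An unbounded sequence of levels of $\cO_\Gamma G$ maps regularly into $\cO_\Delta H$ if and only if there is a non-trivial continuous homomorphism $\Phi\colon G\to H$ with $\Phi(\Gamma)\subseteq\Delta$.
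\end{corx}

For example, if $\Gamma,\Delta<\SU(2)$ are generated by independent random pairs, then a comparison of traces shows that almost surely neither warped cone embeds into the other.

More can be said when $\Gamma\acts G$ has a spectral gap. For simple $G$ this holds whenever the generators have algebraic entries \cite{BG,BdS}.

\begin{thmx}\label{C}
Let $\Gamma<G$ be dense with a spectral gap, and let $\Delta$ be a hyperbolic (for instance, free) subgroup of a compact connected Lie group $H$. The following are equivalent:
\begin{enumerate}
\item an unbounded sequence of levels of $\cO_\Gamma G$ embeds coarsely into $\cO_\Delta H$;
\item $\cO_\Gamma G$ embeds coarsely into $\cO_\Delta H$;
\item $\Gamma=\Phi^{-1}(\Delta)$ for a continuous homomorphism $\Phi\colon G\to H$.
\end{enumerate}
\end{thmx}

In fact, along a subsequence, the embeddings lie at bounded mean square distance from maps of the form $x\mapsto\Phi(x)h$ (Theorem~\ref{close}). If $H=G$ is simple, condition (3) says that an automorphism of $G$ carries $\Gamma$ \emph{onto} $\Delta$.

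With a spectral gap one can also drop all injectivity assumptions. We say that a sequence of maps \emph{collapses} if, outside sets of arbitrarily small measure, their images have bounded diameter.

\begin{thmx}\label{D}
Let $\Gamma<G$ be dense with a spectral gap and let $\Delta\acts N$ be free. Exactly one of the following holds:
\begin{itemize}
\item every coarsely Lipschitz sequence of maps from levels of $\cO_\Gamma G$ to levels of $\cO_\Delta N$ collapses;
\item there are a non-trivial homomorphism $\varphi\colon\Gamma\to\Delta$ and a $\varphi$-equivariant Lipschitz map $G\to N$.
\end{itemize}
\end{thmx}

Hume \cite{Hume} used separation profiles to find a continuum of expanders that differ up to regular maps, and \cite{FNvL} gives a continuum of super-expanders without quasi-isometric subsequences. We obtain a much stronger form of incomparability, for families that contain graphs of comparable sizes.

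\begin{corx}\label{E}
There are continuum many subgroups $\Gamma_\theta<\SO(5)$ such that the levels of each $\cO_{\Gamma_\theta}\SO(5)$ yield super-expanders and, for $\theta\neq\theta'$, every coarsely Lipschitz sequence of maps from levels of $\cO_{\Gamma_\theta}\SO(5)$ to levels of $\cO_{\Gamma_{\theta'}}\SO(5)$ collapses.
\end{corx}

Expanders of large girth can be placed inside finitely generated groups by small cancellation \cite{Gromov,Osajda}, and for sparse sequences of graphs the resulting groups are lacunary hyperbolic. No such group contains the expanders considered here.

\begin{thmx}\label{F}
Let a non-amenable group $\Gamma$ act freely on $M$. No unbounded sequence of levels of $\cO_\Gamma M$ embeds coarsely, or maps regularly, into
\begin{enumerate}
\item a lacunary hyperbolic group, or
\item a box space of a hyperbolic group or of a linear $\mathrm{CAT}(0)$ group.
\end{enumerate}
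\end{thmx}

The second item covers the super-expanders of Lafforgue \cite{Lafforgue}. Results excluding a coarse \emph{equivalence} between warped cones and box spaces were obtained in \cite{dLV,Vigolo-pi1}.

\subsection*{Method}
We lift a map between levels to the asymptotically faithful covering of Sawicki and Wu \cite{SW}. This produces a homomorphism to $\Delta$, the holonomy, which is Lipschitz for the stable length. This step is close to the use of coarse fundamental groups in \cite{DK,FNvL,Vigolo-pi1}, and the idea of bounding stable lengths is taken from \cite{FNvL}.

Two difficulties remain. The holonomy changes with the level, and the ratio of the two scales is unknown, so the lifted maps need not converge. For the first, we apply the valuations of Guentner, Higson, and Weinberger \cite{GHW} to traces, and show that the holonomies have only finitely many characters. This takes the place of property FSL. For the second, we show that on a single high level the lifted map is already close to an equivariant one. A logarithmic substitute for the spectral gap, available for all dense subgroups \cite{Varju}, is enough here.

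Semisimplicity cannot be omitted: by \cite[Theorem A.1]{Sawicki}, due to Kielak and Sawicki, the warped cone over a circle rotation can be quasi-isometric to one over an action of the trivial group. We do not know whether hyperbolicity is needed in Theorem~\ref{C}, or whether Theorem~\ref{F}(1) holds for all finitely generated groups.

\section{Definitions}\label{definitions}

A \emph{manifold} is a closed connected Riemannian manifold of positive dimension. Compact Lie groups carry bi-invariant metrics, and $m$ is the Haar probability measure on $G$. We fix a finite symmetric generating set $S$ of $\Gamma$ and write $\F$ for the free group on the set $S$. It acts through $\Gamma$ wherever $\Gamma$ acts. Word length is denoted by $|\cdot|$, and word metrics are left-invariant.

\begin{defi}[Roe \cite{Roe}]
For an isometric action $\Gamma\acts M$ and $t>0$, the \emph{level} $tM$ is the set $M$ with the metric
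\[d_\Gamma(x,x')=\min_{\gamma\in\Gamma}\big(|\gamma|+t\,d(\gamma x,x')\big).\]
The \emph{warped cone} $\cO_\Gamma M$ is the family $(tM)_{t>0}$.
\end{defi}

For isometric actions this formula agrees with the general definition, see \cite[Section~2]{Sawicki}. Suppose that $\Gamma$ acts freely and that its closure in $\Isom(M)$ is non-trivial, connected, and semisimple. Then the preimage of $\Gamma$ in the universal cover of the closure acts semisimply, and its levels are uniformly quasi-isometric to the original ones.

\begin{defi}\label{maps}
A map $f\colon tM\to Y$ to a metric space is \emph{$L$-controlled} if $d(f(x),f(x'))\leq L$ whenever $t\,d(x,x')<1$ or $x'\in Sx$. Let $t_n\to\infty$. A sequence of maps $f_n\colon t_nM\to Y_n$
\begin{itemize}
\item is \emph{coarsely Lipschitz} if all $f_n$ are $L$-controlled for a common $L$;
\item is a \emph{coarse embedding} if it is coarsely Lipschitz and for every $R$ the preimages of $R$-balls have $d_\Gamma$-diameter bounded independently of $n$;
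\item is \emph{regular} if it is coarsely Lipschitz and for every $R$ there is $C$ such that the preimage under $f_n$ of any $R$-ball is covered by $C$ balls of radius $1/t_n$ in $(M,d)$;
\item \emph{collapses} if for every $\eta>0$ there is $R$ such that for each $n$ the preimage of some $R$-ball in $Y_n$ has normalised volume at least $1-\eta$.
\end{itemize}
\end{defi}

A $d_\Gamma$-ball of radius $R$ about $x$ lies in $\bigcup_{|\gamma|\leq R}B(\gamma x,R/t)$, so coarse embeddings are regular. On the graphs approximating the levels, regularity is the notion of \cite{BST}. A coarsely Lipschitz sequence is at bounded distance from a sequence of Borel maps with finite images, and we always take our maps to be of this form.

If a group $\Lambda$ acts isometrically on a metric space $Z$, the \emph{stable length} of $\lambda\in\Lambda$ is
\[\ell(\lambda)=\lim_{j\to\infty}d(z,\lambda^jz)/j.\]
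It does not depend on $z$, and it is at most $d(z,\lambda z)$. For an element of a finitely generated group we use the word metric, unless stated otherwise.

We will use the following form of the covering from \cite{SW}.

\begin{lem}\label{covering}
Let $\Delta\acts N$ be free. Equip $Z_\tau=\Delta\times N$ with the metric $|a^{-1}a'|+\tau d(y,y')$ and with the diagonal action of $\Delta$.
\begin{enumerate}
\item The map $q(a,y)=a^{-1}y$ identifies the metric quotient $Z_\tau/\Delta$ with the level $\tau N$.
\item Given $R$, for large $\tau$ every non-trivial element of $\Delta$ moves every point of $Z_\tau$ by more than $R$.
\item Stable lengths in $Z_\tau$ and in the word metric of $\Delta$ coincide.
\end{enumerate}
\end{lem}
\begin{proof}
For $\lambda\in\Delta$ and $b=a^{-1}\lambda a'$, the distance from $(a,y)$ to $\lambda(a',y')$ equals $|b|+\tau d\big(q(a,y),b\,q(a',y')\big)$. This gives (1). It also gives (2), since the finitely many $b\neq e$ with $|b|\leq R$ move all points of $N$ by a definite amount. Item (3) holds because $N$ is bounded.
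\end{proof}

By the Mostow--Palais theorem \cite{Mostow}, we may regard $N$ as an invariant smooth submanifold of an orthogonal representation $W=\R^k$ of the compact group $\Isom(N)$. The Riemannian and Euclidean distances on $N$ are bi-Lipschitz equivalent, and a group acting freely on $N$ becomes a subgroup of $\mathrm O(k)$.

Recall that a finitely generated group $\Lambda$ has \emph{property A} if for all $\eps,L>0$ there are $R$ and a map $\xi\colon\Lambda\to\Prob(\Lambda)$ such that $\supp\xi_z\subseteq B(z,R)$ and $\|\xi_z-\xi_{z'}\|_1\leq\eps$ whenever $d(z,z')\leq L$. It passes to direct products and holds for abelian and for hyperbolic groups \cite{Roe-book}.

\begin{thm}[Guentner--Higson--Weinberger \cite{GHW}]\label{GHW}\mbox{}
\begin{enumerate}
\item Let $\mathcal A$ be a finitely generated subring of $\C$, with field of fractions $K$. A subset of $\mathcal A$ that is bounded with respect to each absolute value on $K$ is finite. (The bound may depend on the absolute value.)
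\item Finitely generated linear groups have property A.
\end{enumerate}
\end{thm}

For a vector $\xi$ in a unitary representation of $\F$ put
\[D(\xi)=\Big(\sum_{s\in S}\|s\xi-\xi\|^2\Big)^{1/2}.\]
Let $\Gamma<G$ be dense. For an irreducible representation $(\pi,V_\pi)$ of $G$, denote by $|\pi|$ the norm of its highest weight. Let $\kappa(r)$ be the largest number in $[0,1]$ such that $D(\xi)\geq\kappa(r)\|\xi\|$ for all $\xi\in V_\pi$ and all $\pi$ with $0<|\pi|\leq r$. The same inequality then holds in direct sums of these representations. The group $\Gamma$ has a \emph{spectral gap} if $\inf_r\kappa(r)>0$. In general one has the following version of the Solovay--Kitaev theorem.

\begin{thm}[Varj\'u {\cite[Theorem 6]{Varju}}]\label{SK}
If $\Gamma<G$ is dense, there is $c>0$ such that $\kappa(r)\geq c/\log r$ for all $r\geq2$.
\end{thm}

Any bound of the form $c(\log r)^{-A}$ would serve equally well below.

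\section{The holonomy of a map}\label{holonomy section}

Let $\Gamma\acts M$ be semisimple and let $p\colon X\to M$ be the Riemannian universal cover. As $G$ is simply connected, its action lifts to an isometric action on $X$ for which $p$ is equivariant. We keep this notation throughout.

\begin{prop}\label{lift}
Let a group $\Lambda$ act isometrically on $Z$, and let $q\colon Z\to Y=Z/\Lambda$ satisfy $d(qz,qz')=\min_\lambda d(z,\lambda z')$. Assume that $d(z,\lambda z)>4L$ for all $z\in Z$ and $\lambda\neq e$. Then for every $L$-controlled $f\colon tM\to Y$ there are a Borel map $F\colon X\to Z$ with $q\circ F=f\circ p$ and a homomorphism $\varphi\colon\F\to\Lambda$ such that for all $x,x'\in X$ and $w\in\F$
\begin{align}
d(F(x),F(x'))&\leq L\big(t\,d(x,x')+1\big),\label{lip}\\
d(F(wx),\varphi(w)F(x))&\leq L|w|,\label{equi}\\
\ell(\varphi(w))&\leq L|w|.\label{stable}
\end{align}
\end{prop}

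We call $F$ a \emph{lift} of $f$, and $\varphi$ its \emph{holonomy}. For $\lambda\in\Lambda$, the map $\lambda F$ is a lift with holonomy $\lambda\varphi\lambda^{-1}$.

\begin{proof}
Let $E=\{(x,z)\in X\times Z : q(z)=f(p(x))\}$ and let $U_x$ be the open ball of radius $1/t$ about $x$. For $(x,z)\in E$ and $x'\in U_x$, there is exactly one point $\sigma_{x,z}(x')$ over $f(p(x'))$ within distance $L$ of $z$. For fixed $x$, the graphs of the maps $\sigma_{x,z}$ partition the part of $E$ lying over $U_x$.

If $\sigma_{x,z}$ and $\sigma_{x',z'}$ agree at one point, then $d(z,z')\leq2L$. Their values at any point of $U_x\cap U_{x'}$ then lie in one orbit and within distance $4L$, so they agree there too. Hence these graphs are the sheets of a covering $E\to X$. Since $X$ is simply connected, the covering has a continuous section $x\mapsto(x,F(x))$. The ball $U_x$ is connected, so $F=\sigma_{x,F(x)}$ on $U_x$. In particular $F$ is Borel, and \eqref{lip} follows by subdividing a geodesic.

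Fix $s\in S$. For each $x$ there is a unique $\lambda(x)\in\Lambda$ with $d(F(sx),\lambda(x)F(x))\leq L$. If $x'\in U_x$, then consecutive points in the list
\[\lambda(x)F(x),\quad F(sx),\quad F(sx'),\quad \lambda(x')F(x'),\quad \lambda(x')F(x)\]
are within distance $L$, so $\lambda(x)=\lambda(x')$. Thus $\lambda(x)$ is a constant, which we define to be $\varphi(s)$. Inequality \eqref{equi} holds for the free generators, hence for their inverses, and then for all $w$ by induction on the length.

Finally, the orbit $Gx$ is compact, so $F(Gx)$ is bounded by \eqref{lip}. By \eqref{equi},
\[d(F(x),\varphi(w)^jF(x))\leq\diam F(Gx)+Lj|w|.\]
Dividing by $j$ and letting $j\to\infty$, we get \eqref{stable}.
\end{proof}

\section{Trivial holonomy, box spaces, and lacunary hyperbolic groups}\label{trivial section}

If the holonomy vanishes, the lift is a coarsely Lipschitz map from the level to the covering space. When that space has property A, a familiar argument (compare \cite{Roe}) produces almost invariant sets.

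In the next two statements $\Gamma\acts M$ is semisimple, $\Delta$ has property A, and $Z_n$ is either $\Delta$ or one of the spaces $Z_{\tau_n}$. We are given $f_n\colon t_nM\to Y_n$, Borel maps $F_n\colon X\to Z_n$, and $1$-Lipschitz maps $q_n\colon Z_n\to Y_n$ with $q_n\circ F_n=f_n\circ p$. Finally, $T\subseteq\Gamma$ is a non-empty finite set such that
\begin{equation}\label{bounded}
\sup\big\{d(F_n(\gamma x),F_n(x)) : \gamma\in T,\ x\in X,\ n\geq1\big\}<\infty.
\end{equation}

\begin{lem}\label{folner}
Fix $x_0\in X$. For every $\eps>0$ there are $R$ and Borel sets $A_n\subseteq G$ of positive measure such that $\diam F_n(A_nx_0)\leq R$ and $m(\gamma A_n\triangle A_n)\leq\eps\,m(A_n)$ for all $\gamma\in T$.
\end{lem}
\begin{proof}
Rounding $\tau y\in W$ to a lattice point gives quasi-isometric embeddings $Z_\tau\to\Delta\times\Z^k$ with constants independent of $\tau$. So we may assume that all $F_n$ take values in one group $\Lambda$ with property A. Choose $\xi$ for $\eps/|T|$ and for the supremum in \eqref{bounded}. Fix $n$ and put $a_i(g)=\xi_{F_n(gx_0)}(i)$ for $i\in\Lambda$. Then
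\[\sum_{i}\sum_{\gamma\in T}\int_G|a_i(\gamma g)-a_i(g)|\,dg\ \leq\ \eps\ =\ \eps\sum_i\int_Ga_i(g)\,dg.\]
Write both sides as integrals over $r>0$, using the sets $A_{i,r}=\{a_i>r\}$. It follows that some $A_{i,r}$ of positive measure satisfies $\sum_{\gamma\in T} m(\gamma A_{i,r}\triangle A_{i,r})\leq\eps\,m(A_{i,r})$. The set $F_n(A_{i,r}x_0)$ lies in a ball about $i$ whose radius depends only on $\xi$.
\end{proof}

\begin{cor}\label{trivial}\mbox{}
\begin{enumerate}
\item If $(f_n)$ is regular, then the group $\langle T\rangle$ is amenable.
\item If $M=G$, $T=S$, and $\Gamma$ has a spectral gap, then $(f_n)$ collapses.
\end{enumerate}
\end{cor}
\begin{proof}
(1) Let $\nu_n$ be the image of the normalised measure on $A_n$ under $g\mapsto g\,p(x_0)$. We have $\|\gamma\nu_n-\nu_n\|\leq\eps$ for $\gamma\in T$, in the total variation norm. The measure $\nu_n$ is carried by the preimage of an $R$-ball, hence by $C$ balls of radius $1/t_n$, with $C$ independent of $n$. So a weak$^*$ limit point $\nu$ of $(\nu_n)$ is a probability measure with finite support, and it still satisfies $\|\gamma\nu-\nu\|\leq\eps$.

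As $\eps\to0$, the functions $\sqrt\nu$ are almost invariant vectors for $\langle T\rangle$ in $\ell^2(M)$. Stabilisers are finite, so this representation is contained in a multiple of the regular one. Thus $\langle T\rangle$ is amenable.

(2) Take $x_0=e$. The spectral gap, applied to the function $1_{A_n}-m(A_n)$, gives
\[(\inf\kappa)^2\,m(A_n)(1-m(A_n))\leq|S|\,\eps\,m(A_n).\]
Hence $m(A_n)\geq1-C\eps$ with $C$ independent of $\eps$ and $n$, while $\diam f_n(A_n)\leq R$.
\end{proof}

This already suffices for Theorem~\ref{F}.

\begin{prop}\label{quotients}
Let $\Gamma\acts M$ be semisimple, let $\Delta$ have property A, and let $\Delta_n\lhd\Delta$ be subgroups whose non-trivial elements have stable length greater than $4L$ in $\Delta$. Then no sequence of $L$-controlled maps $t_nM\to\Delta/\Delta_n$ is regular.
\end{prop}
\begin{proof}
Proposition~\ref{lift} applies to $\Delta_n\acts\Delta$. By \eqref{stable} we have $\ell(\varphi_n(s))\leq L$ for $s\in S$, so the holonomy $\varphi_n$ is trivial. Then \eqref{equi} gives \eqref{bounded} with $T=S$. If the sequence were regular, $\Gamma$ would be amenable by Corollary~\ref{trivial}. But $\Gamma$ is dense in $G$, so it is not virtually solvable, and it contains a non-abelian free group by the Tits alternative \cite{Tits}.
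\end{proof}

\begin{proof}[Proof of Theorem~\ref{F}]
We first reduce to semisimple actions. Let $K$ be the identity component of the closure of $\Gamma$ in $\Isom(M)$. The subgroup $\Gamma\cap K$ is dense in $K$ and has finite index in $\Gamma$, so $K$ is not abelian. The commutator subgroup of $\Gamma\cap K$ is dense in the connected semisimple group $[K,K]$. The pairs that generate a dense subgroup of $[K,K]$ form a non-empty open set \cite{Field}, so $\Gamma$ contains such a pair. Replace $\Gamma$ by the preimage, in the universal cover of $[K,K]$, of the group generated by this pair. The new action is semisimple, and a regular sequence remains regular. Suppose then that $(f_n)$ is regular and $L$-controlled.

(1) By \cite[Theorem 3.3]{OOS}, a lacunary hyperbolic group $\Lambda$ is the direct limit of epimorphisms $\Lambda_1\to\Lambda_2\to\cdots$, compatible with finite generating sets, where $\Lambda_i$ is $\delta_i$-hyperbolic, the $i$th map has injectivity radius $r_i$, and $\delta_i=o(r_i)$. Balls of a fixed radius stabilise, so $r_i\to\infty$. Hence for infinitely many $i$ we have $r_i\leq r_j$ for all $j\geq i$, and then non-trivial elements of the kernel of $\Lambda_i\to\Lambda$ have length at least $r_i$.

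In a $\delta$-hyperbolic group, the stable length of an element differs from the minimal length of its conjugates by $O(\delta+1)$ \cite[Chapter 10]{CDP}. So for a suitable $i$ all non-trivial elements of the kernel have stable length greater than $4L$. This contradicts Proposition~\ref{quotients} with $\Delta=\Lambda_i$.

(2) A box space is a family $(\Delta/\Delta_i)$, where $(\Delta_i)$ is a decreasing sequence of finite index normal subgroups with trivial intersection. The groups in question have property A and only finitely many conjugacy classes of stable length at most $4L$ \cite[II.6 and III.$\Gamma$.3]{BH}. For large $i$, the subgroup $\Delta_i$ avoids the non-trivial ones among these classes. By regularity, only finitely many $f_n$ take values in a given finite quotient. Proposition~\ref{quotients} again gives a contradiction.
\end{proof}

\section{Finitely many holonomies}\label{finite section}

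Inequality \eqref{stable} does not bound the word length of $\varphi(s)$, even up to conjugation in $\Delta$, in any evident way. It does control the traces.

\begin{prop}\label{finite}
Let $\Delta<\mathrm U(k)$ be finitely generated and let $L>0$. The homomorphisms $\varphi\colon\F\to\Delta$ satisfying $\ell(\varphi(w))\leq L|w|$ for all $w\in\F$ fall into finitely many equivalence classes of unitary representations of $\F$.
\end{prop}
\begin{proof}
Let $\mathcal A\subseteq\C$ be the ring generated by the entries of a finite symmetric generating set of $\Delta$, and let $K$ be its field of fractions. Take an absolute value $|\cdot|_\nu$ on $K$ and extend it to the algebraic closure $\overline K$. The operator norm associated with the maximum norm on $\overline K{}^k$ is submultiplicative and bounds eigenvalues. Let $B_\nu\geq1$ bound the norms of the generators.

If $\alpha$ is an eigenvalue of $a\in\Delta$, then $|\alpha|_\nu^j\leq B_\nu^{|a^j|}$ for all $j$, and therefore $|\alpha|_\nu\leq B_\nu^{\ell(a)}$. Thus every $\varphi$ as in the statement satisfies
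\[|\tr\varphi(w)|_\nu\leq k\,B_\nu^{L|w|}.\]
These traces belong to $\mathcal A$. By Theorem~\ref{GHW}(1), for each fixed $w$ the number $\tr\varphi(w)$ takes only finitely many values as $\varphi$ varies.

Consider the regular functions $(\rho,\rho')\mapsto\tr\rho(w)-\tr\rho'(w)$ on the affine variety $\Hom(\F,\mathrm{GL}_k(\C))^2$. By Hilbert's basis theorem, finitely many of them generate the same ideal as all of them. So the character of a $k$-dimensional representation is determined by its values on a fixed finite set of words, and our homomorphisms have only finitely many characters. Finite-dimensional unitary representations with the same character are unitarily equivalent.
\end{proof}

\section{Straightening almost equivariant maps}\label{straight section}

Let $\Gamma<G$ be dense and let $\sigma\colon\F\to\mathrm U(k)$ be any homomorphism. The formula $(w\cdot v)(g)=\sigma(w)v(w^{-1}g)$ defines a unitary representation of $\F$ on $L^2(G;\C^k)$. Its invariant vectors are the $\sigma$-equivariant maps; let $P$ be the orthogonal projection onto them. The following lemma rests on the standard device of passing from an almost intertwiner $T$ to $TT^*$.

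\begin{lem}\label{almost}
There is a constant $C$, depending only on $G$, $S$, and the equivalence class of $\sigma$, with the following property. If $t\geq1$, $\eps>0$, and $v\colon G\to\C^k$ is an $\eps t$-Lipschitz map with $D(v)\leq\eps$, then
\[\|v-Pv\|_2\leq C\eps/\kappa(2t).\]
\end{lem}
\begin{proof}
By the Peter--Weyl theorem, $L^2(G;\C^k)$ is an orthogonal sum of copies of the representations $V_\pi\otimes\C^k$ of $\F$. We claim that there is $c>0$ such that
\begin{equation}\label{twisted}
D(T)\geq c\,\kappa(2|\pi|)\,\|T\|
\end{equation}
for all $\pi$ and all $T\in V_\pi\otimes\C^k$ orthogonal to the invariant vectors.

As $G$ is semisimple, only finitely many $\pi$ have dimension less than $2k$. For these the claim holds because $D$ is a norm on the complement of the invariant vectors.

Let $\dim\pi\geq2k$ and $\|T\|=1$. View $T$ as an operator $(\C^k)^*\to V_\pi$, use Hilbert--Schmidt norms, and put $Q=TT^*$. Since $\sigma$ is unitary, $(s\cdot T)(s\cdot T)^*=\pi(s)Q\pi(s)^{-1}$. Consequently $D(Q)\leq2D(T)$ for the action by conjugation. The operator $Q$ is positive, of trace $1$, and of rank at most $k$, so $\|Q\|^2\geq1/k$. Its traceless part $Q_0$ therefore satisfies
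\[\|Q_0\|^2=\|Q\|^2-\frac1{\dim\pi}\geq\frac1{2k}.\]
The traceless operators on $V_\pi$ form a sum of irreducible representations $\pi'$ of $G$ with $0<|\pi'|\leq2|\pi|$. Hence $2D(T)\geq D(Q_0)\geq\kappa(2|\pi|)/\sqrt{2k}$, which proves \eqref{twisted}.

Now write $v=v_1+v_2$, where $v_1$ consists of the components with $|\pi|\leq t$. The Laplacian of $G$ acts on the $\pi$-isotypic component by a scalar at least $c'|\pi|^2$. So $c't^2\|v_2\|_2^2\leq\|\nabla v\|_2^2\leq(\eps t)^2\dim G$, that is, $\|v_2\|_2\leq C'\eps$. On the other hand, \eqref{twisted} gives
\[c\,\kappa(2t)\,\|v_1-Pv_1\|_2\leq D(v_1)\leq D(v)\leq\eps.\]
Adding the two estimates completes the proof.
\end{proof}

Let now $\Gamma\acts M$ be semisimple, let $\Delta\acts N$ be free, and let $f_n\colon t_nM\to\tau_nN$ be $L$-controlled, with $\tau_n\to\infty$. By Lemma~\ref{covering} and Proposition~\ref{lift}, for large $n$ the map $f_n$ has a lift
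\[F_n=(u_n,v_n)\colon X\to\Delta\times N,\qquad f_n(p(x))=u_n(x)^{-1}v_n(x),\]
with holonomy $\varphi_n\colon\F\to\Delta$. By \eqref{stable}, Lemma~\ref{covering}(3), and Proposition~\ref{finite}, the $\varphi_n$ define only finitely many classes of representations on $W\otimes\C$. In particular, they have only finitely many different kernels.

\begin{prop}\label{straight}
Assume that $\eta_n=1/(\tau_n\kappa(2t_n))$ tends to $0$. Then for all large $n$, and for any choice of the lift, $\varphi_n$ factors through $\Gamma$ and there is a $\varphi_n$-equivariant Lipschitz map $\psi_n\colon X\to N$ such that
\[\Big(\int_Gd\big(v_n(gx),\psi_n(gx)\big)^2\,dg\Big)^{1/2}\leq C\eta_n\quad\text{for all }x\in X,\]
where $C$ does not depend on $n$.
\end{prop}
\begin{proof}
We drop the index $n$ and write $C$ for various constants independent of it. In the Euclidean norm of $W$, inequalities \eqref{lip} and \eqref{equi} give
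\[\|v(x)-v(x')\|\leq\frac C\tau\big(t\,d(x,x')+1\big),\qquad\|v(sx)-\varphi(s)v(x)\|\leq\frac C\tau\quad(s\in S).\]
Replace each coordinate $v^i$ of $v$ by the function $x\mapsto\inf_{x'}\big(v^i(x')+Ct\,d(x,x')/\tau\big)$. We obtain a $Ct/\tau$-Lipschitz map $v'\colon X\to W$ with $\sup\|v'-v\|\leq C/\tau$.

The orbit maps $G\to X$ are uniformly Lipschitz, because they lift the orbit maps $G\to M$. Therefore each of the maps $v'_x(g)=v'(gx)$ satisfies the assumptions of Lemma~\ref{almost} with $\sigma=\varphi$ and $\eps=C/\tau$. As only finitely many classes of $\sigma$ occur,
\[\|v'_x-Pv'_x\|_2\leq C\eta\quad\text{for all }x\in X.\]

Let $K$ be the closure of $\{(w,\varphi(w)) : w\in\F\}$ in $G\times\Isom(N)$, and set
\[\bar v(x)=\int_K h\,v'(g^{-1}x)\,d(g,h).\]
This map is Lipschitz and $\varphi$-equivariant. The representation of $\F$ on $L^2(G;W)$ extends continuously to $K$, in which $\F$ has dense image, so $P$ is given by averaging over $K$. Hence $\bar v(gx)=(Pv'_x)(g)$, and
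\begin{equation}\label{L2}
\Big(\int_G\|v(gx)-\bar v(gx)\|^2\,dg\Big)^{1/2}\leq C\eta.
\end{equation}

The function $g\mapsto\dist(\bar v(gx),N)$ is continuous and $\Gamma$-invariant, hence constant. Since $v$ takes values in $N$, \eqref{L2} shows that $\dist(\bar v(x),N)\leq C\eta$ for \emph{every} $x$. For large $n$ we may therefore compose $\bar v$ with the nearest-point retraction of a closed tubular neighbourhood onto $N$. This retraction is Lipschitz and commutes with $\Isom(N)$. The composition $\psi$ is Lipschitz, $\varphi$-equivariant, and within $C\eta$ of $\bar v$, which gives the required estimate.

If $w\in\F$ is trivial in $\Gamma$, then $\varphi(w)$ fixes $\psi(x)$. As $\Delta$ acts freely, $\varphi(w)=e$.
\end{proof}

\section{Superrigidity}\label{main section}

The following is a more precise form of Theorem~\ref{A}.

\begin{thm}\label{main}
Let $\Gamma\acts M$ be semisimple, let $\Delta\acts N$ be free, and let $f_n\colon t_nM\to\tau_nN$ be a regular sequence. Then Proposition~\ref{straight} applies, and for all large $n$ the homomorphism $\varphi_n\colon\Gamma\to\Delta$ has finite kernel.
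\end{thm}
\begin{proof}
The level $\tau N$ is covered by $C(1+\tau)^{\dim N}$ unit balls. By regularity, $M$ is covered by $C'(1+\tau_n)^{\dim N}$ balls of radius $1/t_n$. Comparing volumes, we see that $\tau_n$ grows at least like a positive power of $t_n$. By Theorem~\ref{SK} we have $\eta_n\to0$.

Suppose that $\ker\varphi_n$ is infinite for infinitely many $n$. There are finitely many kernels, so along a subsequence they are all equal to one infinite normal subgroup $\Gamma_0\lhd\Gamma$. The closure of $\Gamma_0$ is a normal subgroup of $G$ of positive dimension, so it contains a simple factor of $G$. Hence $\Gamma_0$ is not virtually solvable, and by the Tits alternative it contains a pair $T$ generating a non-abelian free group.

Since $\varphi_n$ is trivial on $T$, inequality \eqref{equi} implies \eqref{bounded}. The group $\Delta$ is linear, so it has property A. By Corollary~\ref{trivial}(1) the group $\langle T\rangle$ is amenable, which is a contradiction.
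\end{proof}

For translation actions, equivariant maps come from homomorphisms.

\begin{lem}\label{affine}
Let $\Gamma<G$ be dense, let $\varphi\colon\Gamma\to H$ be a homomorphism to a Lie group, and let $\psi\colon G\to H$ be continuous and $\varphi$-equivariant. Then $\varphi$ extends to a continuous homomorphism $\Phi\colon G\to H$, and $\psi(g)=\Phi(g)\psi(e)$.
\end{lem}
\begin{proof}
The map $\Phi(g)=\psi(g)\psi(e)^{-1}$ is continuous and agrees with $\varphi$ on $\Gamma$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{B}]
One implication follows from Theorem~\ref{main} and Lemma~\ref{affine}. Conversely, if $\Phi(\Gamma)\subseteq\Delta$, then the maps $\Phi\colon tG\to tH$ are uniformly Lipschitz. As $G$ is simple and $\Phi$ is non-trivial, $\Phi$ is a finite covering of a compact submanifold of $H$. So the preimage of a ball of radius $R/t$ is covered by a number of balls of radius $1/t$ that does not depend on $t$. An $R$-ball in $tH$ lies in boundedly many balls of radius $R/t$, so the maps are regular.
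\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}]
Let $f_n\colon t_nG\to\tau_nN$ be a coarsely Lipschitz sequence that does not collapse. For some $\eta>0$, the radius needed for the preimage of a ball to have measure $1-\eta$ tends to infinity along a subsequence. Pass to it. Then $\tau_n\to\infty$, and no further subsequence collapses. As $\kappa$ is bounded below, Proposition~\ref{straight} provides $\varphi_n$ and $\psi_n$. By \eqref{equi} and Corollary~\ref{trivial}(2), only finitely many $\varphi_n$ are trivial. So the second alternative holds.

Conversely, let $\psi\colon G\to N$ be Lipschitz and equivariant for a non-trivial $\varphi$. The maps $\psi\colon tG\to tN$ are uniformly Lipschitz. We claim that the $\varphi(\Gamma)$-invariant measure $\psi_*m$ has no atoms. An atom would have a finite orbit, so $\varphi(\Gamma)$ would be finite by freeness. Then $\ker\varphi$ would be dense in $G$, so $\psi$ would be constant, and $\varphi$ would be trivial by freeness again.

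It follows that the $\psi_*m$-measure of balls of radius $R/t$ tends to $0$ uniformly as $t\to\infty$. The same then holds for $R$-balls in $tN$, so the maps do not collapse.
\end{proof}

To get many examples we add a varying generator, as in \cite{FNvL}.

\begin{proof}[Proof of Corollary~\ref{E}]
The group $\Gamma_*=\SO(5,\Z[1/5])$ is finitely generated, has property (T), and is dense in $\SO(5)$. Its translation action has a spectral gap with coefficients in every Banach space of non-trivial type; see \cite[Section~4]{dLV}, which builds on work of Margulis, Lafforgue, and Liao. Choose continuum many angles $\theta$ whose cosines are algebraically independent over $\Q$. Let $g_\theta$ be the rotation of a coordinate plane by $\theta$, and put $\Gamma_\theta=\langle\Gamma_*,g_\theta\rangle$. The spectral gaps pass to $\Gamma_\theta$, so its levels yield super-expanders \cite{dLV,superexp}.

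Let $\widetilde\Gamma_\theta$ be the preimage of $\Gamma_\theta$ in $\Spin(5)$. It contains a dense subgroup with property (T), so it has a spectral gap. Suppose that a coarsely Lipschitz sequence from $\cO_{\Gamma_\theta}\SO(5)$ to $\cO_{\Gamma_{\theta'}}\SO(5)$ does not collapse. Then neither does its composition with the covering map. Theorem~\ref{D} and Lemma~\ref{affine} give a non-trivial continuous homomorphism $\Phi\colon\Spin(5)\to\SO(5)$ with $\Phi(\widetilde\Gamma_\theta)\subseteq\Gamma_{\theta'}$.

Up to equivalence, the standard representation is the only non-trivial real representation of $\Spin(5)$ of dimension five. So $\Gamma_{\theta'}$ contains an element of trace $3+2\cos\theta$. All entries of elements of $\Gamma_{\theta'}$ are algebraic over $\Q(\cos\theta')$, and hence $\theta=\theta'$.
\end{proof}

\section{Hyperbolic targets}\label{hyperbolic section}

So far we have controlled the coordinate $v_n$ of the lift. When $\Delta$ is hyperbolic, we can control $u_n$ as well.

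\begin{thm}\label{close}
Let $\Gamma<G$ be dense with a spectral gap, let a hyperbolic group $\Delta$ act freely on $N$, and let $f_n\colon t_nG\to\tau_nN$ be a regular sequence. After passing to a subsequence, there are a homomorphism $\varphi\colon\Gamma\to\Delta$ with finite kernel and $\varphi$-equivariant Lipschitz maps $\psi_n\colon G\to N$ such that
\[\sup_n\int_Gd_\Delta\big(f_n(x),\psi_n(x)\big)^2\,dx<\infty,\]
where $d_\Delta$ is the metric of the level $\tau_nN$.
\end{thm}
\begin{proof}
We use Theorem~\ref{main}, with $X=G$, and start by normalising the lifts. By \eqref{equi}, for $s\in S$ the finite sets $U=u_n(G)$ and $\varphi_n(s)U$ are at Hausdorff distance at most $L$. Let $c\in\Delta$ minimise $r(a)=\max_{b\in U}d(a,b)$. Then $r(\varphi_n(s)c)\leq r(c)+L$. In a hyperbolic group, the set $\{a : r(a)\leq\min r+L\}$ has diameter bounded independently of $U$ \cite[Lemma III.$\Gamma$.3.3]{BH}. Thus $|c^{-1}\varphi_n(s)c|$ is bounded. After replacing $F_n$ by $c^{-1}F_n$ and passing to a subsequence, we may assume that $\varphi_n=\varphi$ does not depend on $n$.

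By \eqref{equi}, the difference $|u_n(sx)|-|u_n(x)|$ is now uniformly bounded. The spectral gap implies that the functions $x\mapsto|u_n(x)|$ have bounded variance. We claim that their means are bounded too.

Otherwise, $|u_n|\to\infty$ in measure along a subsequence. A limit point of the corresponding measures $(u_n)_*m$ on $\Delta\cup\partial\Delta$ is then carried by $\partial\Delta$. It is $\varphi(\Gamma)$-invariant, because $u_n(sx)$ and $\varphi(s)u_n(x)$ are within distance $L$, and sequences at bounded distance have the same limits in $\partial\Delta$. A subgroup of a hyperbolic group that preserves a probability measure on the boundary is virtually cyclic. This is impossible, since $\Gamma$ is non-amenable and $\ker\varphi$ is finite.

So $|u_n|$ is bounded in $L^2(G)$. Since $f_n=u_n^{-1}v_n$, we have
\[d_\Delta\big(f_n(x),\psi_n(x)\big)\leq|u_n(x)|+\tau_n\,d\big(v_n(x),\psi_n(x)\big).\]
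By Proposition~\ref{straight}, the last term has $L^2$-norm at most $C/\inf\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Clearly (2) implies (1).

Assume (1), and let $(f_n)$ be a coarse embedding. By Theorem~\ref{close} and Lemma~\ref{affine}, along a subsequence we have $\psi_n(x)=\Phi(x)h_n$, where $h_n\in H$ and $\Phi\colon G\to H$ is a continuous homomorphism with $\Phi(\Gamma)\subseteq\Delta$. Moreover, there is $C$ such that each of the sets
\[B_n=\{x\in G : d_\Delta(f_n(x),\Phi(x)h_n)\leq C\}\]
has measure greater than $1/2$.

Let $g\in\Phi^{-1}(\Delta)$ and pick $x_n\in B_n\cap g^{-1}B_n$. Then
\[d_\Delta\big(f_n(x_n),f_n(gx_n)\big)\leq2C+|\Phi(g)|.\]
Hence $d_\Gamma(x_n,gx_n)\leq R$ in $t_nG$, with $R$ independent of $n$. By bi-invariance of the metric, $g$ lies within $R/t_n$ of the finite set $\{\gamma\in\Gamma : |\gamma|\leq R\}$. Letting $n\to\infty$, we get $g\in\Gamma$. This proves (3).

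Assume (3). The maps $\Phi\colon tG\to tH$ are uniformly Lipschitz. The kernel of $\Phi$ is compact and countable, hence finite, so $\Phi$ is a finite covering of the submanifold $\Phi(G)$. Thus there is $C$ such that
\[\dist\big(g,\Phi^{-1}(b)\big)\leq C\,d(\Phi(g),b)\quad\text{for all }g\in G\text{ and }b\in\Phi(G).\]
Fix $R$ and suppose that $d_\Delta(\Phi(x),\Phi(x'))\leq R$ in $tH$. Then some $b\in\Delta$ with $|b|\leq R$ lies within $R/t$ of $\Phi(x'x^{-1})$. There are finitely many elements of length at most $R$, and $\Phi(G)$ is closed. So if $t$ exceeds some $t_0(R)$, then $b\in\Phi(G)$.

In that case $x'x^{-1}$ is within $CR/t$ of an element of the finite set $\Phi^{-1}(\{b\in\Delta : |b|\leq R\})$, which is contained in $\Gamma$. Hence $d_\Gamma(x,x')$ is bounded in terms of $R$. For $t\leq t_0(R)$ we have $d_\Gamma(x,x')\leq t_0(R)\diam G$. This proves (2).
\end{proof}

\end{document}
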